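# Concentration of Random Hives with Arbitrary Boundary Conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study uniformly random augmented hives of size $n$, real or integer valued, whose two prescribed sides are arbitrary deterministic vectors. We prove that every entry of the hive fluctuates by at most $n^{-c}$ times its natural scale, for an absolute constant $c>0$. This answers the concentration questions of Narayanan, Sheffield and Tao, who treated real hives with GUE boundary data. The proof adapts Huang's analysis of lozenge tilings by dynamical loop equations and characteristics.

## 1. Introduction

Hives are discrete concave functions on a triangular grid, introduced by Knutson and Tao [KT99]. The number of integer hives with sides $\lambda,\mu,\nu$ is the Littlewood–Richardson coefficient $c_{\lambda\mu}^\nu$. The volume of the polytope of real hives determines the law of the spectrum $\nu$ of a sum of two independent unitarily invariant matrices with spectra $\lambda$ and $\mu$ [KT01]. In both settings, fixing $\lambda$ and $\mu$ gives a natural random hive whose third side $\nu$ is random.

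The third side satisfies a law of large numbers governed by free convolution; for the integer case see [Bia95, BG, CNS]. Much less is known about the interior. Narayanan and Sheffield [NS] proved a large deviation principle for real hives with regular boundary data, leaving open whether the optimal shape is unique. Narayanan, Sheffield and Tao [NST] proved that if $\lambda$ and $\mu$ are independent GUE spectra of width of order $n$, then each entry has variance $o(n^4)$. They asked whether real hives concentrate for general boundary conditions, and whether integer hives do. Later work concerns the limit for GUE boundary data [Nar25] and hives built from deformed GUE minor processes [Nar26]. To our knowledge, both questions have remained open.

We answer them as follows. The precise statement is Theorem 2.2.

**Theorem 1.1.** *For arbitrary $\lambda$ and $\mu$ with entries of size $O(n)$, every entry of the random real or integer hive has variance $O(n^{4-c})$, where $c>0$ is an absolute constant.*

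As in [NST], we write the hive as a function of two independent Gelfand–Tsetlin patterns. The argument of [NST] then uses log-concavity and decorrelation of GUE gaps. We instead view the patterns as lozenge tilings and bound the variance by the squared lengths of double-dimer loops. It remains to show that no loop occupies more than a fraction $n^{-c}$ of the domain, in the mean square sense.

For this we use the main idea of Huang [Hua]. There a tiling is read as a Markov chain with Vandermonde transition weights. Dynamical loop equations (see also [GH]) control each step on all mesoscopic scales, and the steps are summed along characteristics of the complex Burgers equation, as was done for Dyson Brownian motion in [HL]. In [Hua] this gives an upper bound $n^\delta$ on height fluctuations, for arctic curves with at most one cusp. We use the same mechanism for a *lower* bound: along a characteristic the height is nearly a martingale that gains a constant amount of variance on each dyadic scale.

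Local limits of these tilings are known [Gor, Agg]. However, we need a polynomial rate that is uniform in the boundary data and in the lattice spacing, so we prove all the tiling estimates from scratch.

Section 2 states the results, and Section 3 describes the characteristics. Section 4 proves the main theorem assuming Proposition 4.4. That proposition is proved in Section 5, using moment estimates derived from the loop equation in Section 6 and a real-rootedness lemma proved in Appendix A.

**Notations.** We write $\mathbb H$ for the upper half-plane and $\Delta(a_1,\dots,a_q)=\prod_{i<j}(a_i-a_j)$. Logarithms are principal. The constants $c,C>0$, and those implicit in $O(\cdot)$, $\lesssim$ and $\asymp$, are absolute and may change from line to line.

## 2. Main Results

### 2.1. Hives and Augmented Hives

A *hive* of size $n$ is a real array $h(i,j)$, $0\le j\le i\le n$, with $h(0,0)=0$ and

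$$
\begin{aligned}
h(i,j)+h(i-1,j-1)&\ge h(i-1,j)+h(i,j-1), && 1\le j<i\le n,\\
h(i,j)+h(i,j-1)&\ge h(i+1,j)+h(i-1,j-1), && 1\le j\le i<n,\\
h(i,j)+h(i+1,j)&\ge h(i+1,j+1)+h(i,j-1), && 1\le j\le i<n.
\end{aligned}\tag{2.1}
$$

Its sides are the nonincreasing vectors

$$\lambda_i=h(i,0)-h(i-1,0),\qquad \mu_j=h(n,j)-h(n,j-1),\qquad \nu_i=h(i,i)-h(i-1,i-1).$$

For a nonincreasing $\lambda\in\mathbb Z^n$, let $\dim\lambda$ be the dimension of the corresponding irreducible representation of $U(n)$.

**Definition 2.1.** For nonincreasing $\lambda,\mu\in\mathbb Z^n$, the *random integer hive* equals each integer hive $h$ with sides $\lambda,\mu$ with probability $\dim\nu(h)/(\dim\lambda\,\dim\mu)$. For strictly decreasing $\lambda,\mu\in\mathbb R^n$, the *random real hive* has density proportional to $\Delta(\nu(h))$ on the polytope of hives with sides $\lambda,\mu$.

An *augmented hive* is a hive together with a Gelfand–Tsetlin pattern with top row $\nu$. The laws above are the hive marginals of the uniform measures on augmented hives.

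### 2.2. Concentration Estimates

Put $D=(\lambda_1-\lambda_n)+(\mu_1-\mu_n)$ in the real case, and $D=n+(\lambda_1-\lambda_n)+(\mu_1-\mu_n)$ in the integer case. By subtracting an affine function from $h$, we may and do assume $\lambda_n=\mu_n=0$. Then $h$ is $D$-Lipschitz in each coordinate, so its natural scale is $nD$.

**Theorem 2.2.** *There are absolute constants $c,C>0$ such that, for all $n,\lambda,\mu$, the random real or integer hive satisfies*

$$\operatorname{Var}h(i,j)\le Cn^{-c}(nD)^2,\qquad 0\le j\le i\le n.$$

**Corollary 2.3.** *With probability at least $1-Cn^{-c}$ we have $\max|h-\mathbb Eh|\le n^{1-c}D$. For all $\nu$ outside a set of probability $Cn^{-c}$, the same holds, with the same centering, for the uniformly random hive with the three sides $\lambda,\mu,\nu$.*

*Proof.* Apply Chebyshev's inequality on a grid of mesh $n^{1-c'}/10$, with $c'$ one fifth of the exponent in Theorem 2.2, and use the Lipschitz bound. Given $\nu$ the hive is uniform, so the second claim follows from Markov's inequality. ∎

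We do not identify $\mathbb Eh$, and we do not address the further question in [NST] of whether its scaling limit is unique.

In outline, the proof shows that two points can lie on the same loop only if the difference of their heights is fairly concentrated. Near frozen points, loops are rare. At liquid points, the height has conditional variance at least $c\log n$. It is also a sum of independent Bernoulli variables, so its characteristic function is polynomially small. Theorem 2.2 is trivial for bounded $n$, so from now on $n$ is large.

## 3. Complex Burgers Equation

### 3.1. Gelfand–Tsetlin Patterns and Complex Slopes

Fix a partition $\lambda$ with at most $n$ parts and an integer $D\ge n+\lambda_1$. Let $T$ be a uniformly random semistandard tableau of shape $\lambda$ with entries at most $n$. Let $\lambda^k$ be the shape formed by the entries at most $k$, and put $x_i^k=\lambda_i^k+k-i$ for $1\le i\le k$. These particles lie in $[0,D-1]$ and interlace:

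$$x_{i+1}^k\le x_i^{k-1}<x_i^k.\tag{3.1}$$

Let $\mathcal F_k$ be generated by $x^n,\dots,x^k$. By Weyl's dimension formula, the rows form a Markov chain in decreasing $k$. For $Y$ interlacing with $x^k$,

$$\mathbb P(x^{k-1}=Y\mid\mathcal F_k)=(k-1)!\,\Delta(Y)/\Delta(x^k).\tag{3.2}$$

Let $\rho_k$ be the indicator of $\bigcup_i[x_i^k-1,x_i^k]$, and define

$$Q_k(z)=\prod_i(z-x_i^k),\qquad g_k(z)=\frac{Q_k(z+1)}{Q_k(z)},\qquad \chi_k=\frac1{g_k-1},$$

$$\Lambda_k(z)=\int\rho_k(s)\log(z-s)\,ds,\qquad f_k=\Lambda_k'.$$

On $\mathbb H$ we have $g_k=e^{f_k}$ and $-\pi<\operatorname{Im}f_k<0$. Hence $\chi_k$ maps $\mathbb H$ to itself, and

$$f_k=\log(1+\chi_k)-\log\chi_k,\qquad \chi_k'=-\chi_k(1+\chi_k)f_k'.\tag{3.3}$$

Since $g_k=1+k/z+O(z^{-2})$, both $g_k-1$ and $1-1/g_k$ are Cauchy transforms of positive measures of mass $k$. The first measure is supported in $[0,D]$. Taking the reciprocal of its Cauchy transform gives

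$$\chi_k(z)=\frac{z-a_k}{k}+\int\frac{\varrho_k(ds)}{s-z},\tag{3.4}$$

where $a_k\in[0,D]$ and $\varrho_k$ is a finitely supported positive measure on $[0,D]$ of mass at most $D^2/k$. In particular, $\operatorname{Im}\chi_k(z)\ge\operatorname{Im}z/k$.

### 3.2. Characteristics

We will see that $f_k$ approximately solves the complex Burgers equation $f_{k-1}-f_k=(1+\chi_k)f_k'$. Its characteristic starting from $w\in\mathbb H$ is described by

$$\chi_*=\chi_n(w),\quad v_*=1+\chi_*,\quad f_*=f_n(w),\quad b=\operatorname{Im}\chi_*,\quad \ell=\frac{|\chi_*v_*|}{b},$$

$$z_j=w-(n-j)v_*,\qquad \eta_j=\operatorname{Im}z_j,\qquad t_j=\eta_j/b,\qquad s_j=\eta_j/\ell.$$

Here $t_j$ is the remaining lifetime of the characteristic, $\ell$ is the microscopic length scale, and $s_j$ is the distance to the real axis in microscopic units. We have

$$\max\{1,b,|\chi_*|,|v_*|\}\le\ell=\frac1{\sin|\operatorname{Im}f_*|},\qquad t_{j-1}=t_j-1.\tag{3.5}$$

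While $\eta_j>0$ we also have $s_j\le t_j\le j$, by (3.4). Since $s_j$ is proportional to $t_j$, we have $\sum_{i>j}t_i^{-1}s_i^{-r}\le s_j^{-r}/r$ for $r>0$. We use this repeatedly.

We track two random quantities,

$$\delta_j=\ell\,|f_j(z_j)-f_*|,\qquad p_j=\ell\,\eta_j\,|f_j'(z_j)|.$$

**Lemma 3.1.** *Suppose $s_j\ge10$ and $\delta_j\le1/2$.*

1. *On the disc $|z-z_j|\le0.9\eta_j$, for $r=1,2$,*
$$|\chi_j-\chi_*|\lesssim b,\quad \operatorname{Im}\chi_j\asymp b,\quad |\chi_j|\asymp|\chi_*|,\quad |1+\chi_j|\asymp|v_*|,\quad |\chi_j^{(r)}|\lesssim\frac b{\eta_j^r},\quad |f_j^{(r)}|\lesssim\frac1{\ell\eta_j^r}.$$
2. *At $z_j$ we have $|\chi_j-\chi_*|\le2b\delta_j/(1-\delta_j)$, $\ |\chi_j'|=(1+O(\delta_j))p_j/t_j$, and $p_j\le1+O(\delta_j)$.*
3. *For $|z-z_j|\le\ell$ we have $|\chi_j-\chi_*|\lesssim b(\delta_j+1/s_j)$ and $|\chi_j'|\lesssim(p_j+1/s_j)/t_j$.*

*Proof.* By (3.5), the map $f\mapsto1/(e^f-1)$ sends the disc of radius $1/\ell$ about $f_*$ into $\mathbb H$. The Schwarz lemma gives $|\chi_j(z_j)-\chi_*|\le\delta_j|\chi_j(z_j)-\overline{\chi_*}|$, which implies the first bound in (2).

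By the Schwarz–Pick lemma, $\chi_j$ stays at bounded hyperbolic distance from $\chi_*$ on the disc $|z-z_j|\le0.95\eta_j$. Together with (3.3) and Cauchy's estimates, this gives (1). The rest of (2) follows from (3.3) and $|\chi_j'(z)|\le\operatorname{Im}\chi_j(z)/\operatorname{Im}z$. Part (3) follows from (1) and (2). ∎

### 3.3. The Liquid Region

Set $\beta=n^{-1/1000}$ and $\eta_\circ=\beta^{10}D$. For $\beta n\le k\le(1-\beta)n$, put $m=n-k$. The characteristic from $w$ reaches row $k$ at

$$\Phi(w)=w-m(1+\chi_n(w))=\frac kn\,w-m+\frac{ma_n}n+m\int\frac{\varrho_n(ds)}{w-s}.$$

For $z\in\mathbb H$, the equation $\Phi(w)=z$ has exactly one root $\omega(z)$ in $\mathbb H$, counted with multiplicity (compare [Bia97]). Indeed, no root is real. As $z\to\mathrm i\infty$, one root escapes to infinity in $\mathbb H$ and the others approach the poles from below. In particular, $\omega$ is analytic.

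**Definition 3.2.** The *liquid region* $\mathfrak L$ is the set of integer points $(k,y)$ with $\beta n\le k\le(1-\beta)n$, $\ 0\le y\le D$ and $\operatorname{Im}\chi_n(\omega(y+\mathrm i\eta_\circ))\ge\beta D/n$.

**Proposition 3.3.** *Fix a constant $S\ge10$, and let $n$ be large. Let $\beta n\le k\le(1-\beta)n$ and $0\le y\le D$.*

1. *The characteristic with $z_k=y+\mathrm i\eta_\circ$ has $s_k\ge n^{0.95}$.*
2. *If $(k,y)\in\mathfrak L$, there is a characteristic with $\operatorname{Re}z_k=y$, $\ s_k=S$, $\ s_n\ge n^{0.95}$ and $p_n\le1-s_n^{-0.01}$.*

*Proof.* Let $z=y+\mathrm i\eta$ with $0<\eta\le\eta_\circ$, and let $w=\omega(z)$. If $|w|\ge2D$, then $|\Phi(w)-kw/n|\le3D$. Hence $|w-s|\le L:=6D/\beta$ for all $s\in[0,D]$. Since $v_*=(w-z)/m$ and $D\ge n$, we get $|v_*|,|\chi_*|\lesssim D/(\beta^2n)$. With $b\ge\operatorname{Im}w/n$, this gives

$$1/\ell\gtrsim\beta^4n\operatorname{Im}w/D^2.\tag{3.6}$$

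For $\eta=\eta_\circ$ we have $\operatorname{Im}w\ge\eta_\circ$, so $s_k\gtrsim\beta^{24}n$. This proves (1).

Put $I=m\int|w-s|^{-2}\varrho_n(ds)$, so that $k/n-I=\eta/\operatorname{Im}w>0$. Then

$$\operatorname{Re}\Phi'(w)=\frac kn-I+2m\int\frac{(\operatorname{Im}w)^2}{|w-s|^4}\varrho_n(ds)\ge\frac kn\Big(\frac{\operatorname{Im}w}L\Big)^2.$$

Thus $(\operatorname{Im}\omega(y+\mathrm i\eta))^3$ varies by at most $3L^2\eta_\circ/\beta\lesssim\beta^7D^3$ over $0<\eta\le\eta_\circ$.

Now let $(k,y)\in\mathfrak L$. At $\eta=\eta_\circ$ we have $\operatorname{Im}w\ge mb\ge\beta^2D$. Therefore $\operatorname{Im}w\ge\beta^2D/2$ for all $\eta\le\eta_\circ$, and (3.6) gives $s_n\gtrsim\beta^8n$. The ratio $\eta/\ell$ is continuous in $\eta$ and at most $\eta$, so by (1) we can choose $\eta$ with $s_k=S$.

It remains to bound $p_n=t_n|\chi_n'(w)|$. Put $J=n\int|w-s|^{-2}\varrho_n(ds)$. By (3.4), $1+J=n/t_n=n/(m+t_k)$. Since $t_k=m\eta/(\operatorname{Im}w-\eta)\lesssim\beta^8n$, we have $\beta/2\le J\le1/\beta$. Also, $n\chi_n'(w)$ is an average of numbers $1+Je^{2\mathrm i\varphi}$ with $|\sin\varphi|\ge\operatorname{Im}w/L\gtrsim\beta^3$. As $|1+Je^{2\mathrm i\varphi}|^2=(1+J)^2-4J\sin^2\varphi$, we conclude that

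$$1-p_n^2\gtrsim\beta^6J(1+J)^{-2}\gtrsim\beta^7=n^{-0.007}.$$

For large $n$ this implies $1-p_n\ge s_n^{-0.01}$. ∎

## 4. Hives and Double-Dimer Loops

### 4.1. Hives from Pairs of Tableaux

We use standard facts on Knuth equivalence and crystal operators [Ful, LLT]. For a word, let $G_i$ be the largest size of a union of $i$ weakly increasing subsequences. By Greene's theorem [Gre], $G_i$ is the total length of the first $i$ rows of the insertion shape, and strictly decreasing subsequences similarly give the columns. Inserting or deleting one letter changes $G_i$ by at most one.

For a tableau $T$, let $\operatorname{diag}(T)$ list its entries in order of increasing content (column minus row), with each diagonal read in decreasing order. Let $T_{[j]}$ consist of the top $j$ rows of $T$. The next lemma is a form of the Littlewood–Richardson rule; see [PV] for the correspondence with hives.

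**Lemma 4.1.** *Let $T,U$ be independent uniform tableaux of shapes $\lambda,\mu$ with entries at most $n$. Then the random integer hive has the law of*

$$h(i,j)=G_i\big(\operatorname{diag}(U_{[j]})\operatorname{diag}(T)\big).\tag{4.1}$$

*Proof.* The rows of $T$ are weakly increasing subsequences of $\operatorname{diag}(T)$, and its columns are strictly decreasing ones. By Greene's theorem, the insertion shape of $\operatorname{diag}(T)$ is the shape of $T$. Applying this to the entries at most $k$, for each $k$, shows that $\operatorname{diag}(T)$ inserts to $T$. So we may use row words in (4.1). Then $h$ records the insertion shapes of certain suffixes of $\operatorname{row}(U)\operatorname{row}(T)$.

These shapes are preserved by the crystal operators. Each connected component contains exactly one reverse lattice word, and has $\dim\nu$ elements, where $\nu$ is the weight of that word. For this word, row $i$ of $T$ consists of $i$'s, and the shape of each suffix is its weight. Hence

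$$h(i,j)=\sum_{r\le i}\Big(\lambda_r+\sum_{q\le j}a_{rq}\Big),$$

where $a_{rq}$ counts the letters $r$ in row $q$ of $U$. The three lines of (2.1) say, respectively, that the $a_{rq}$ are nonnegative, that the word is reverse lattice, and that $U$ is column strict. Thus components correspond bijectively to hives. ∎

### 4.2. Double-Dimer Loops

Define the height function of $T$ by $H(k,y)=\#\{i:x_i^k>y\}$. Triangulate $[0,n]\times[-1,D]$ with edges in the directions $(1,0),(0,1),(1,1)$. The values of $H$ on the boundary are deterministic. Interlacing says exactly that the three numbers

$$H(k,y-1)-H(k,y),\qquad H(k,y)-H(k-1,y-1),\qquad 1+H(k-1,y-1)-H(k,y-1)$$

lie in $\{0,1\}$. Their sum is one. We say that the triangle $\tau_{(k,y)}$, with vertices $(k,y),(k,y-1),(k-1,y-1)$, has *type* 1, 2 or 3 according to which of them equals one.

Type 2 means that $x_i^{k-1}<y<x_i^k$ for some $i$, where $x_k^{k-1}=-\infty$. The boxes of $T$ correspond to the type 2 triangles with $y\ge0$. The box at $(k,y)$ has entry $k$, content $y-k+1$ and row number $H(k,y)$.

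Let $H'$ be an independent copy of $H$. On each triangle, $H-H'$ takes at most two consecutive values. So the edges along which it changes are crossed by disjoint simple loops of the dual graph. These are the *double-dimer loops*, see [Ken]. We have

$$H-H'=\sum_\gamma\sigma_\gamma\mathbf 1_{\operatorname{int}\gamma},\qquad \sigma_\gamma=\pm1.$$

Let $|\gamma|$ be the number of edges crossed by $\gamma$. It is twice the number of triangles $\tau_u$ that $\gamma$ visits.

To *flip* $\gamma$, subtract $\sigma_\gamma\mathbf 1_{\operatorname{int}\gamma}$ from $H$ and add it to $H'$. This exchanges the increments of $H$ and $H'$ on the edges crossed by $\gamma$, and changes no other increment. Hence, given the loops, the signs $\sigma_\gamma$ are independent and uniform. This remains true if we also condition on the orbit of $(H,H')$ under flips.

**Lemma 4.2.** *Take independent copies $(T,U)$ and $(T',U')$. Then $\operatorname{Var}h(i,j)\le2\,\mathbb E\sum_\gamma|\gamma|^2$, where the sum is over the loops of $(T,T')$ and of $(U,U')$.*

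*Proof.* Flip a loop $\gamma$ of $(U,U')$. A pair $(k,y)$ can enter or leave the set of boxes of $U_{[j]}$ in two ways:

- the edge from $(k-1,y-1)$ to $(k,y)$ is crossed by $\gamma$; or
- this edge lies inside $\gamma$, and the row number passes between $j$ and $j+1$.

The second happens at most once on each diagonal, and only on diagonals that $\gamma$ crosses. So $\operatorname{diag}(U_{[j]})$ changes by at most $2|\gamma|$ insertions and deletions. The same holds for loops of $(T,T')$.

By (4.1), a flip changes $X=h(i,j)-h'(i,j)$ by at most $4|\gamma|$. Flipping all loops sends $X$ to $-X$, so $X$ has mean zero on each orbit. The Efron–Stein inequality [ES] for the signs gives $2\operatorname{Var}h(i,j)=\mathbb EX^2\le4\,\mathbb E\sum_\gamma|\gamma|^2$. ∎

**Lemma 4.3.** *The probability that $\tau_u$ and $\tau_{u'}$ are visited by the same loop is at most $2\big|\mathbb Ee^{\mathrm i\pi(H(u)-H(u'))/3}\big|^2$.*

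*Proof.* Let $N$ be the number of loops separating $u$ from $u'$. Averaging over the signs shows that the squared modulus equals $\mathbb E\,2^{-N}$. If $\gamma$ visits both triangles, then $u$ and $u'$ can be joined to $\gamma$ without crossing another loop, so $N\le1$. ∎

### 4.3. Proof of Theorem 2.2

The following proposition is proved in Section 5.

**Proposition 4.4.** *In the setting of Section 3.1, the following hold.*

1. *Summing over $u\in\{1,\dots,n\}\times\{0,\dots,D\}$ outside $\mathfrak L$,*
$$\sum_{u\notin\mathfrak L}\mathbb P(\text{a loop visits }\tau_u)\lesssim n^{1-c}D.$$
2. *If $u=(k,y)\in\mathfrak L$ and $u'=(k',y')$ with $k'\ge k+n^{0.6}$, then $\big|\mathbb Ee^{\mathrm i\pi(H(u)-H(u'))/3}\big|\lesssim n^{-c}$.*

*Proof of Theorem 2.2.* The sum $\sum_\gamma|\gamma|^2$ is four times the number of pairs $(u,u')$ whose triangles lie on a common loop. We bound the expected number of such pairs in three parts.

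- Pairs with a point outside $\mathfrak L$ contribute $O(n^{2-c}D^2)$, by Proposition 4.4(1).
- Pairs with $|k-k'|<n^{0.6}$ contribute $O(n^{1.6}D^2)$.
- The remaining pairs contribute $O(n^{2-c}D^2)$, by Lemma 4.3 and Proposition 4.4(2).

Lemma 4.2 now gives the integer case.

For the real case, fix $n$ and apply the integer case to $\lfloor N\lambda\rfloor$ and $\lfloor N\mu\rfloor$. By Weyl's formula, expectations of continuous functions of $h/N$ are Riemann sums. As $N\to\infty$ they converge to integrals against a constant multiple of $\Delta(\nu)/(\Delta(\lambda)\Delta(\mu))$ on the bounded hive polytope. The constants $c,C$ do not depend on $N$, so the bound passes to the limit. ∎

## 5. Analysis Along Characteristics

### 5.1. Dynamical Equation

Fix a characteristic. Define the noise $\varepsilon_j$ in one step of the chain by

$$1+\varepsilon_j(z)=j\,\chi_j(z)\,\frac{Q_{j-1}(z)}{Q_j(z)},\tag{5.1}$$

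and put

$$\widehat\varepsilon_j=\mathbf 1_{\delta_j\le1/2}\sup_{|z-z_j|\le\eta_j/2}|\varepsilon_j(z)|,\qquad \xi_j(z)=\mathbf 1_{\delta_j\le1/2}\int_0^1\varepsilon_j(z-v_*+a)\,da.$$

The following proposition is proved in Section 6.

**Proposition 5.1.** *For non-real $z,z'$ we have $\mathbb E[\varepsilon_j(z)\mid\mathcal F_j]=0$ and*

$$\mathbb E[\varepsilon_j(z)\varepsilon_j(z')\mid\mathcal F_j]=\frac j{j+1}\,\frac{\chi_j(z)-\chi_j(z')}{z-z'}-\frac1{j+1}.\tag{5.2}$$

*If $s_j\ge10$, then*

$$\mathbb E[\widehat\varepsilon_j^{\,2}\mid\mathcal F_j]\lesssim\frac1{t_j},\qquad \mathbb E[\widehat\varepsilon_j^{\,4}\mid\mathcal F_j]\lesssim\frac1{t_js_j}.\tag{5.3}$$

Let $W(\chi)=v_*\log(1+\chi)-\chi_*\log\chi$. Its derivative

$$W'(\chi)=\frac{\chi-\chi_*}{\chi(1+\chi)}\tag{5.4}$$

vanishes at $\chi_*$. This is the cancellation gained by moving along the characteristic.

**Lemma 5.2.** *Suppose $s_j\ge10$ and $\delta_j\le1/2$. For $|z-z_j|\le\eta_j/4$,*

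$$\Lambda_{j-1}(z-v_*)=\Lambda_j(z)-\log j-W(\chi_j(z))+R_j(z)+\int_0^1\log\big(1+\varepsilon_j(z-v_*+a)\big)da,\tag{5.5}$$

*where $R_j$ is analytic and $|R_j(z)|\lesssim\sup_{|z'-z|\le\ell}|\chi_j'(z')|\lesssim1/t_j$.*

*Proof.* By interlacing, $\sum_i\log(z-x_i^{j-1})-\sum_i\log(z-x_i^j)$ has imaginary part in $(-\pi,0)$. So we may take principal logarithms in (5.1). Integrate the resulting identity over the unit segment from $z-v_*$ to $z-\chi_*$. With $A=\log(1+\chi_j)$ and $B=\log\chi_j$, we have $\Lambda_j'=A-B$. This gives (5.5) with

$$-W(\chi_j(z))+R_j(z)=\int_z^{z-v_*}A-\int_z^{z-\chi_*}B.$$

Equivalently,

$$R_j(z)=-\int_0^1v_*\big[A(z-av_*)-A(z-a\chi_*)\big]da-\int_0^1\big[W(\chi_j(z-a\chi_*))-W(\chi_j(z))\big]da.$$

In the first integral the two arguments differ by at most $1$, and $|v_*A'|\lesssim|\chi_j'|$. In the second they differ by at most $\ell$, and $|W'(\chi_j)|\lesssim1/\ell$. Both bounds follow from Lemma 3.1(1). ∎

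### 5.2. Local Law

For $n\ge a>a'$ with $s_{a'}\ge10$, let $\Omega(a,a')$ be the event that for all $a'\le j<a$ we have $\widehat\varepsilon_{j+1}\le1/2$ and

$$\ell\,\Big|\sum_{i=j+1}^a\xi_i'(z_i)\Big|+\ell\eta_j\Big|\sum_{i=j+1}^a\xi_i''(z_i)\Big|+\sum_{i=j+1}^a\frac{\widehat\varepsilon_i^{\,2}}{s_i}\le s_j^{-0.9}.\tag{5.6}$$

The first two sums are martingales in decreasing $j$. By (5.3), Cauchy's estimates and Doob's inequality, the maximum of the left side over a block $s\le s_j\le2s$ has conditional expectation $O(1/s)$. Also, $\sum_i\mathbb P(\widehat\varepsilon_i>1/2\mid\mathcal F_a)\lesssim1/s_{a'}$. Markov's inequality and a union bound over dyadic blocks give

$$\mathbb P\big(\Omega(a,a')^c\mid\mathcal F_a\big)\lesssim s_{a'}^{-0.1}.\tag{5.7}$$

**Proposition 5.3.** *Suppose $s_k\ge S_0$, a large absolute constant. On $\Omega(n,k)$, and also on $\Omega(n,a)\cap\Omega(a,k)$ for any $k<a<n$, the following hold for $k\le j\le n$.*

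1. *If $s_j\ge s_n^{0.9}$, then $\delta_j\lesssim s_n^{-0.6}$.*
2. *If $p_n\le1-s_n^{-0.01}$ and $s_j\le s_n^{1/2}$, then $\delta_j\lesssim s_j^{-0.9}$ and $p_j\lesssim s_j^{-0.45}$.*

*Proof.* We argue by downward induction from $\delta_n=0$. The bounds obtained keep $\delta_j$ small, so Lemma 5.2 applies at each step.

Differentiate (5.5) once and twice at $z_j$, using $-(W\circ\chi_j)'=(\chi_j-\chi_*)f_j'$. With the right sides evaluated at $z_j$, we get

$$
\begin{aligned}
f_{j-1}(z_{j-1})&=f_j+(\chi_j-\chi_*)f_j'+\xi_j'+O\big((t_j^{-1}+\widehat\varepsilon_j^{\,2})/\eta_j\big),\\
f_{j-1}'(z_{j-1})&=f_j'+\chi_j'f_j'+(\chi_j-\chi_*)f_j''+\xi_j''+O\big((t_j^{-1}+\widehat\varepsilon_j^{\,2})/\eta_j^2\big).
\end{aligned}
$$

Let $N_j$ and $N_j'$ be the sums, over the steps $i>j$, of the last two terms in the first and second lines respectively. By (5.6), $\ell|N_j|+\ell\eta_j|N_j'|\lesssim s_j^{-0.9}$. Put

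$$d_j=\ell\,|f_j(z_j)-f_*-N_j|,\qquad q_j=\ell\eta_j\,|f_j'(z_j)-N_j'|.$$

These differ from $\delta_j$ and $p_j$ by $O(s_j^{-0.9})$. Lemma 3.1 and the relation $\eta_{j-1}=(1-1/t_j)\eta_j$ give

$$d_{j-1}\le d_j+\frac{2p_j\delta_j}{(1-\delta_j)t_j},\tag{5.8}$$

$$q_{j-1}\le q_j-\frac{q_j(1-q_j)}{t_j}+\frac{C(\delta_j+s_j^{-0.9})}{t_j}.\tag{5.9}$$

*Step 1: large scales.* While $\delta_j$ is small, the last term in (5.8) is at most $3\delta_j/t_j$. Grönwall's inequality gives

$$d_j\lesssim\sum_{i>j}\Big(\frac{t_i}{t_j}\Big)^3\frac{s_i^{-0.9}}{t_i}\lesssim\Big(\frac{s_n}{s_j}\Big)^3s_n^{-0.9}.$$

This proves (1).

*Step 2: the derivative becomes small.* Assume the hypotheses of (2), and let $j_1$ be the smallest index with $s_{j_1}\ge s_n^{0.9}$. For $j>j_1$, the last term in (5.9) is $O(s_n^{-0.6}/t_j)$. Hence, as long as $q_j\ge1/4$,

$$1-q_{j-1}\ge(1-q_j)\Big(1+\frac1{5t_j}\Big).$$

The product of these factors over $j_1<j\le n$ is at least $cs_n^{0.02}$, while $1-q_n\ge s_n^{-0.01}$. So $q_j$ drops below $1/4$ at some $j\ge j_1$. The right side of (5.9) is increasing in $q_j$, so $q_j$ then stays at most $1/4$ as long as $\delta_j$ is small. In that range,

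$$q_{j-1}\le\Big(1-\frac3{4t_j}\Big)q_j+\frac{C(\delta_j+s_j^{-0.9})}{t_j}.\tag{5.10}$$

*Step 3: small scales.* Put $e_i=s_n^{-0.6}+s_i^{-0.9}$, which increases as $i$ decreases. Suppose that $\delta_i\le e_i^{1/2}$ for $j<i\le j_1$. Then (5.10) gives

$$p_i\lesssim(t_i/t_{j_1})^{3/4}+e_i^{1/2},\qquad j\le i\le j_1.\tag{5.11}$$

It follows that $\sum_{j<i\le j_1}p_i/t_i\lesssim1+s_n^{-0.3}\log s_n\lesssim1$. Now (5.8) and Grönwall's inequality give $\delta_j\lesssim e_j$. For large $S_0$ this implies $\delta_j\le e_j^{1/2}$, which continues the induction.

Finally, if $s_j\le s_n^{1/2}$, then $e_j\lesssim s_j^{-0.9}$ and $t_j/t_{j_1}\le s_j^{-0.8}$. With (5.11), this proves (2). ∎

### 5.3. Frozen Region Estimates

*Proof of Proposition 4.4(1).* Rows outside $[\beta n,(1-\beta)n]$ contribute $O(\beta nD)$. Fix any other row $k$ and a point $(k,y)\notin\mathfrak L$. Take the characteristic with $z_k=z=y+\mathrm i\eta_\circ$, so that $b<\beta D/n$.

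By Propositions 3.3(1) and 5.3(1), the bound (5.7), and Lemma 3.1, with probability $1-O(n^{-0.09})$ we have

$$\delta_k\lesssim n^{-1/2},\qquad |\chi_k(z)-\chi_*|\lesssim n^{-1/2}b.\tag{5.12}$$

Give each interval $[y'-1,y']$, $y'\in\mathbb Z$, the type of $\tau_{(k,y')}$. Let $\alpha_1,\alpha_2,\alpha_3$ be the masses of the three types under the measure $\eta_\circ|z-s|^{-2}ds$. Their sum is $\pi$, and

$$\alpha_1=-\operatorname{Im}f_k(z),\qquad \alpha_1+\alpha_2=-\arg\frac{Q_{k-1}(z)}{Q_k(z)}=\arg\chi_k(z)-\arg(1+\varepsilon_k(z)).$$

By (5.12), (5.3) and the bound $|\arg(1+\varepsilon)|\le\pi|\varepsilon|$, these masses are within $O(n^{-0.09})$ in $L^1$ of the angles of the triangle with vertices $-1,0,\chi_*$.

The sines of those angles are $b/|\chi_*|$, $b/|v_*|$ and $b/|\chi_*v_*|$. Since $|\chi_*|+|v_*|\ge1$, the two smaller angles have sum at most

$$C\Big(\frac b{|\chi_*|}+\frac b{|v_*|}\Big)\lesssim\sqrt{b\,\kappa(y)},\qquad \kappa(y):=\frac b{|\chi_*|^2}+\frac b{|v_*|^2}.$$

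A loop visits a triangle only if its types in the two copies differ. In that case at least one copy does not have the type of the largest angle. Therefore

$$\sum_{|y'-y|\le\eta_\circ}\mathbb P(\text{a loop visits }\tau_{(k,y')})\lesssim\eta_\circ\Big(\sqrt{\kappa(y)\beta D/n}+n^{-0.09}\Big).\tag{5.13}$$

Take a maximal $\eta_\circ$-separated set of points $y$ with $(k,y)\notin\mathfrak L$. It has $O(D/\eta_\circ)$ elements. By (5.12),

$$\kappa(y)\lesssim\mathbb E\big[|\operatorname{Im}g_k(z)|+\operatorname{Im}(1/g_k(z))\big].$$

The right side is the Poisson integral of a measure of mass $2k$, so its sum over our set is $O(n/\eta_\circ)$. Summing (5.13) and using Cauchy–Schwarz, row $k$ contributes $O(\sqrt\beta\,D)$. ∎

### 5.4. Liquid Region Estimates

*Proof of Proposition 4.4(2).* Let $S\ge S_0$ be a large absolute constant, to be chosen below. Take the characteristic given by Proposition 3.3(2). Let $a$ be the largest index with $s_a\le s_n^{1/2}$. Then $a-k\le t_a\le ns_n^{-1/2}<n^{0.6}$, so $H(u')$ is $\mathcal F_a$-measurable. We claim that

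$$\operatorname{Var}(H(u)\mid\mathcal F_a)\ge c\log n\qquad\text{on }\Omega(n,a).\tag{5.14}$$

Given $\mathcal F_a$, the lower rows form a uniform pattern with top row $x^a$. By Lemma A.1, $H(u)$ is then distributed as a sum of independent Bernoulli variables. For a Bernoulli variable $X$ we have $|\mathbb Ee^{\mathrm i\pi X/3}|^2=1-\operatorname{Var}X$. Hence

$$\big|\mathbb E[e^{\mathrm i\pi H(u)/3}\mid\mathcal F_a]\big|^2\le\exp\big(-\operatorname{Var}(H(u)\mid\mathcal F_a)\big).$$

Together with (5.14) and (5.7), this proves the proposition.

To prove (5.14), we condition on $\mathcal F_a$ and assume that $\Omega(n,a)$ holds. Define

$$M=\sum_{j=k+1}^a\operatorname{Im}\xi_j(z_j),\qquad V=\sum_{j=k+1}^a\frac1{t_j}\asymp\log n.$$

*Step 1: comparing the height with $\Lambda_k$.* Integrating $f_k$ from $y$ to $z_k=y+\mathrm i\eta_k$ gives

$$\operatorname{Im}\Lambda_k(z_k)-\pi H(u)-\eta_k\operatorname{Re}f_k(z_k)=\int\rho_k(y-r)\Big(\arctan\frac{\eta_k}r-\frac{\eta_kr}{r^2+\eta_k^2}\Big)dr.$$

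The kernel is odd and bounded by $C\eta_k^2/(r^2+\eta_k^2)$. So we may replace $\rho_k$ by $\rho_k-1$ if that gives a better bound. The integral is therefore

$$O\big(\eta_k\min\{|\operatorname{Im}f_k(z_k)|,\ \pi-|\operatorname{Im}f_k(z_k)|\}\big).$$

On $\Omega(a,k)$ this is $O(\eta_k/\ell)=O(S)$, and $\eta_k|f_k(z_k)-f_*|\le S$ as well.

*Step 2: comparing $\Lambda_k$ with $M$.* Sum the imaginary parts of (5.5) at $z=z_j$ over $k<j\le a$. On $\Omega(a,k)$, Proposition 5.3(2), Lemma 3.1 and (5.4) give

$$|W(\chi_j(z_j))-W(\chi_*)|+|R_j(z_j)|\lesssim\frac{s_j\delta_j^2+p_j+1/s_j}{t_j}\lesssim\frac{s_j^{-0.45}}{t_j}.$$

The sum of these terms is $O(1)$.

For the last term of (5.5), expand $\log(1+\varepsilon)=\varepsilon-\varepsilon^2/2+O(|\varepsilon|^3)$, keeping the factor $\mathbf 1_{\delta_j\le1/2}$.

- The linear terms sum to $M$.
- By (5.3), the cubic terms have total expectation $O(\sum_jt_j^{-1}s_j^{-1/2})=O(1)$.
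- The quadratic terms, after subtracting their means given $\mathcal F_j$, form a martingale with second moment $O(\sum_jt_j^{-1}s_j^{-1})=O(1)$.
- By (5.2) and Lemma 3.1(3), those means have imaginary parts $O((p_j+1/s_j)/t_j)$. These sum to $O(1)$ on $\Omega(a,k)$.

Combining this with Step 1, the bound (5.7) and Markov's inequality, we find an $\mathcal F_a$-measurable $Z$ such that

$$\mathbb P\big(|\pi H(u)-M-Z|>CS\big)\lesssim S^{-0.1}.\tag{5.15}$$

*Step 3: anti-concentration of $M$.* By (5.2),

$$\mathbb E[\operatorname{Im}\varepsilon_j(z)\operatorname{Im}\varepsilon_j(z')\mid\mathcal F_j]=\frac j{2(j+1)}\operatorname{Re}\Big[\frac{\chi_j(z)-\overline{\chi_j(z')}}{z-\overline{z'}}-\frac{\chi_j(z)-\chi_j(z')}{z-z'}\Big].$$

For $z,z'$ within distance $\ell$ of $z_j$, Lemma 3.1(3) shows that the bracket equals $(1+O(\delta_j+p_j+1/s_j))/t_j$. So for large $S$, the $j$-th increment of $M$ has conditional variance at least $1/(5t_j)$ on $\Omega(a,k)$. This event has probability at least $1/2$, so $\mathbb EM^2\ge V/10$.

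The Burkholder–Rosenthal inequality and (5.3) give $\mathbb EM^4\lesssim V^2$. Since $\mathbb EM=0$, the Paley–Zygmund inequality applied to $(M-r)^2$ gives

$$\mathbb P\big(|M-r|\ge\sqrt V/7\big)\ge c_1\qquad\text{for all }r\in\mathbb R,$$

with $c_1>0$ independent of $S$. Choose $S$ so that the probability in (5.15) is at most $c_1/2$. Then, with probability at least $c_1/2$, the variable $\pi H(u)$ differs from its mean by at least $\sqrt V/7-CS$. This proves (5.14). ∎

## 6. Dynamical Loop Equation

For the chain (3.2), the relations that play the role of the dynamical loop equations of [Hua, GH] have a closed form. Write $\nabla_zF(z)=F(z+1)-F(z)$. All expectations in this section are conditional on $\mathcal F_j$.

**Lemma 6.1.** *For $\zeta=(\zeta_1,\dots,\zeta_p)\in\mathbb C^p$,*

$$\Delta(\zeta)\,\mathbb E\prod_{r=1}^pQ_{j-1}(\zeta_r)=\frac{\nabla_{\zeta_1}\cdots\nabla_{\zeta_p}\big[\Delta(\zeta)\prod_rQ_j(\zeta_r)\big]}{j(j+1)\cdots(j+p-1)}.\tag{6.1}$$

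*Proof.* Write $\Delta(\zeta,Y)=\Delta(\zeta)\Delta(Y)\prod_{r,i}(\zeta_r-Y_i)$ as a determinant of falling factorials, which satisfy $(y)_q=\nabla_y(y)_{q+1}/(q+1)$. Sum each $Y_i$ over $x_{i+1}^j\le Y_i<x_i^j$. The corresponding row of the determinant telescopes, and we obtain

$$\sum_Y\Delta(\zeta,Y)=\frac{\nabla_{\zeta_1}\cdots\nabla_{\zeta_p}\Delta(\zeta,x^j)}{(j+p-1)!}.$$

To see the equality, subtract consecutive $x$-rows in the determinant on the right and expand along the column of degree zero. Now use (3.2). ∎

*Proof of Proposition 5.1.* Put $v=1+\chi_j$ and $c_p=j^p/(j(j+1)\cdots(j+p-1))$. For distinct non-real points, (6.1) can be rewritten as

$$\mathbb E\prod_{r=1}^p(1+\varepsilon_j(\zeta_r))=c_p\,\frac{\det\big[\zeta_r^q+v(\zeta_r)((\zeta_r+1)^q-\zeta_r^q)\big]}{\det[\zeta_r^q]},\tag{6.2}$$

where $1\le r\le p$ and $0\le q<p$. The cases $p=1,2$ give the mean and (5.2).

Now suppose $\delta_j\le1/2$ and $s_j\ge10$, and write $\eta=\eta_j$. Taking $z'=\bar z$ in (5.2) gives

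$$\mathbb E|\varepsilon_j(z)|^2\le\operatorname{Im}\chi_j(z)/\operatorname{Im}z\lesssim1/t_j\qquad\text{for }|z-z_j|\le0.9\eta.$$

The first bound in (5.3) follows because $|\varepsilon_j|^2$ is subharmonic.

For the second bound, put $\zeta_1,\overline{\zeta_3}$ on the circle of radius $0.7\eta$ about $z_j$, and $\zeta_2,\overline{\zeta_4}$ on the circle of radius $0.8\eta$. The four points $\zeta_r$ have mutual distances of order $\eta$.

Take any $p$ of these points, and identify polynomials of degree less than $p$ with their values there. Differentiation $\partial$ becomes a nilpotent matrix of norm $O(1/\eta)$, with diagonal entries $\sum_{r'\ne r}(\zeta_r-\zeta_{r'})^{-1}$. Moreover, $\nabla=e^\partial-1$.

Let $v_0=\operatorname{Re}v_*$, and let $\mathsf U$ be the diagonal matrix with entries $v(\zeta_r)-v_0$. Then $\|\mathsf U\|\lesssim b$ and $|v_0|\le\ell$. Since $1+v_0\nabla$ has determinant one, the ratio of determinants in (6.2) equals

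$$\det(1+v_0\nabla+\mathsf U\nabla)=\det\big(1+\mathsf U\nabla(1+v_0\nabla)^{-1}\big)=1+\operatorname{tr}(\mathsf U\partial)+O(b\ell/\eta^2).$$

Here we used $\nabla(1+v_0\nabla)^{-1}=\partial+O(\ell/\eta^2)$ and $b\le\ell$. Note that $b\ell/\eta^2=1/(t_js_j)$. Also, $c_p=1-\binom p2/j+O(j^{-2})$ and $s_j\le t_j\le j$. Therefore, for every $I\subseteq\{1,2,3,4\}$,

$$\mathbb E\prod_{r\in I}(1+\varepsilon_j(\zeta_r))=1+\sum_{\substack{r,r'\in I\\ r<r'}}\Big(\frac{v(\zeta_r)-v(\zeta_{r'})}{\zeta_r-\zeta_{r'}}-\frac1j\Big)+O\Big(\frac1{t_js_j}\Big).$$

The explicit terms cancel in the alternating sum over $I$. Thus $\big|\mathbb E\prod_{r=1}^4\varepsilon_j(\zeta_r)\big|\lesssim1/(t_js_j)$. By the maximum principle in each variable, the same bound holds at $(z,z,\bar z,\bar z)$ for $|z-z_j|\le0.7\eta$. Subharmonicity of $|\varepsilon_j|^4$ gives the second bound in (5.3). ∎

## Appendix A. Real-Rootedness

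We use the notation of Section 3.1. The argument counts sign changes in the manner of Gantmacher and Krein [GK]. The formula for the law of a row is a discrete version of the spline formula in [Ols].

**Lemma A.1.** *For every top row and all $k,y$, the polynomial $t\mapsto\mathbb E\,t^{H(k,y)}$ has all its roots in $(-\infty,0]$. Consequently, $H(k,y)$ is distributed as a sum of independent Bernoulli variables.*

*Proof.* Let $Z_k(Y)$ be the number of ways to fill in the rows between $x^n$ and $x^k=Y$. We claim that $Z_k(Y)$ is proportional to $\det[\phi_r(Y_i)]_{r,i\le k}$, where the $\phi_r$ form a basis of a space $\mathcal S_k$ of finitely supported real functions on $\mathbb Z$, each with at most $k-1$ sign changes.

For $k=n$, take the functions supported on the top row. For the inductive step, put $\psi_r(x)=\sum_{x'\le x}\phi_r(x')$. Summing the determinant over the rows that interlace with a given $Y$ of length $k-1$ shows that $Z_{k-1}(Y)$ is proportional to

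$$\det\big[\psi_r(\infty),\ \psi_r(Y_1),\ \dots,\ \psi_r(Y_{k-1})\big]_{r\le k}.$$

This is not identically zero. So we can choose the basis with $\psi_1(\infty)=1$ and $\psi_r(\infty)=0$ for $r\ge2$, and let $\mathcal S_{k-1}$ be spanned by $\psi_2,\dots,\psi_k$. The difference sequence of a nonzero finitely supported function has at least one more sign change than the function itself. This proves the claim.

The law of $x^k$ is proportional to $Z_k(Y)\Delta(Y)$. By the Cauchy–Binet formula, $\mathbb E\,t^{H(k,y)}$ is a constant multiple of

$$\det\Big[\sum_x\phi_r(x)\,x^{q-1}\,t^{\mathbf 1_{x>y}}\Big]_{r,q\le k}.$$

Suppose this vanishes at some $t\notin(-\infty,0]$. Then there is a nonzero complex combination $\phi$ of the $\phi_r$ such that $\widetilde\phi(x)=\phi(x)t^{\mathbf 1_{x>y}}$ is orthogonal to all polynomials of degree less than $k$. For almost every $\theta$, the function $\operatorname{Re}(e^{\mathrm i\theta}\widetilde\phi)$ therefore has at least $k$ sign changes, while $\operatorname{Re}(e^{\mathrm i\theta}\phi)\in\mathcal S_k$ has at most $k-1$.

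For any finite complex sequence, the average over $\theta$ of this number of sign changes is $1/\pi$ times the sum of the angles between consecutive nonzero terms. Passing from $\phi$ to $\widetilde\phi$ alters at most one such angle, by at most $|\arg t|<\pi$. So the two averages differ by less than one, a contradiction. ∎
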